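# Lower Bounds on Planar Distance Oracles via Cell Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distances of a planar graph cannot be stored in near-linear space and retrieved in constant time. Consider undirected planar graphs with $n$ vertices and integer weights at most $n$. An exact distance oracle that uses $S\ge n$ words of $\Theta(\log n)$ bits must make $\Omega(\log n/\log(2S/n))$ probes per query. This is $\Omega(\log n)$ for linear space and $\Omega(\log n/\log\log n)$ for space $n\log^{O(1)}n$. The bound allows randomization and bounded error, and it holds when both query vertices lie on the outer face. To our knowledge no superconstant bound was known.

For multiple-source shortest path queries we give a matching upper bound whenever $S\ge n\log^{1+\Omega(1)}n$. We also obtain a time-space tradeoff for $(1+\epsilon)$-approximate oracles. The proof applies the cell sampling method of Panigrahy, Talwar and Wieder to a planar graph whose shortest paths expand like the paths of a butterfly network.

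## 1 Introduction

A distance oracle is a data structure that stores a weighted graph and, given two vertices, reports the length of a shortest path between them. One wants both the space and the query time to be small. Planar graphs are among the most studied inputs, in part because they model road networks.

For several planar problems the best conceivable bounds have been reached. Linear space and constant time suffice for reachability [HRT15], and for $(1+\epsilon)$-approximate distances in undirected graphs when $\epsilon$ is fixed [LW21]. For exact distances, a long line of work has come within a factor $n^{o(1)}$ of this goal [CGL+23]. It has remained open whether the goal itself is attainable. The known lower bounds for graph oracles use butterflies or graphs of high girth, and these are far from planar.

In this work we answer the question in the negative. Our tool is cell sampling, which Panigrahy, Talwar and Wieder [PTW10] used for near neighbor search. One finds a small set of memory cells that suffices to answer many queries. An expansion property then shows that the answers carry more information than the cells can hold. Our main task is to find such a property inside a planar graph.

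### 1.1 Basic Definitions

We work in the cell probe model. The preprocessing algorithm writes a table of $S$ cells of $w$ bits each. The query algorithm receives two vertex names and adaptively reads at most $t\ge1$ cells. Computation is free, and the two algorithms may share random bits.

**Definition 1.1.** An oracle is *exact* if, for every graph and query, it outputs $\mathrm{dist}(u,v)$ with probability at least $2/3$. It is *$(1+\epsilon)$-approximate* if, with that probability, its output lies between $\mathrm{dist}(u,v)$ and $(1+\epsilon)\,\mathrm{dist}(u,v)$.

In the *multiple-source shortest paths* (MSSP) problem, one face is fixed in advance and one vertex of each query lies on it.

### 1.2 Our Contributions

#### 1.2.1 Bounds for Exact Oracles

**Theorem 1.2.** *Let $2\le\Delta\le n\le S$ and $w\ge\log\Delta$, and put $R=Sw/(n\log\Delta)$. Any exact oracle for undirected planar graphs with at most $n$ vertices and weights in $\{1,\dots,\Delta\}$ satisfies*
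$$t=\Omega\left(\frac{\log\Delta}{\log(2R)}\right).$$
*This holds for graphs of maximum degree four, and for queries whose two vertices lie on the outer face at distance at most $\Delta$.*

Take $\Delta=n$ and $w=\Theta(\log n)$. Then linear space forces $t=\Omega(\log n)$, and constant query time forces space $n^{1+\Omega(1)}$. No bound above $\Omega(\log n)$ is known for any explicit static problem with linear space and polynomially many queries.

The theorem uses the weights in an essential way, and we prove nothing for unweighted graphs. For queries between two arbitrary vertices, a gap remains between the theorem and the known upper bounds.

#### 1.2.2 Bounds for Approximate Oracles

Although constant time is possible for fixed $\epsilon$, the space or the time must grow with $1/\epsilon$.

**Theorem 1.3.** *Let $1/n\le\epsilon\le1/4$, $S\ge n$ and $w\ge\log n$. Any $(1+\epsilon)$-approximate oracle for weighted undirected planar graphs satisfies $t=\Omega(\log(1/\epsilon)/\log(2Sw/n))$.*

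#### 1.2.3 An Upper Bound

For MSSP the tradeoff of Theorem 1.2 is the right one.

**Theorem 1.4.** *Let $w=\Theta(\log n)$ and fix $\delta>0$. For $n\log^{1+\delta}n\le S\le n^2$, the optimal query time for MSSP in undirected planar graphs with weights in $\{1,\dots,n\}$ is $\Theta(\log n/\log(S/n))$.*

### 1.3 Related Work

Fakcharoenphol and Rao [FR06] gave an exact oracle with $\tilde O(n)$ space and $\tilde O(\sqrt n)$ time. Logarithmic time was obtained with space $O(n^{5/3})$ [CDW17] and then $O(n^{3/2})$ [GMWW18]. Charalampopoulos et al. [CGL+23] achieve space $n^{1+o(1)}$ with time $\log^{2+o(1)}n$, or space $n\log^{2+o(1)}n$ with time $n^{o(1)}$.

These oracles use MSSP as a component. Klein [Kle05] solved MSSP with $O(n\log n)$ space and $O(\log n)$ time. Long and Pettie [LP21] gave a version with $O(\kappa n^{1+1/\kappa})$ space and $O(\kappa\log\log n)$ time.

For sparse graphs that need not be planar, cell probe lower bounds were proved by Sommer, Verbin and Yu [SVY09] for approximate distances, and by Pătraşcu [Pat11] for reachability in subgraphs of a butterfly.

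**Comparison to [PTW10] and [Pat11]:** Our argument follows the cell sampling scheme of [PTW10], including its union bound over the contents of the sampled cells. An early form of the technique is due to Siegel [Sie04]. Larsen [Lar12] combined it with linearly independent queries to get a logarithmic bound for polynomial evaluation. From [Pat11] we take the idea of asking a batch of queries that forms disjoint paths in a butterfly. The new ingredients are the planar construction, and an expansion lemma that needs the butterfly to be present only approximately.

**Other Models:** Gavoille, Peleg, Pérennes and Raz [GPPR04] proved that distance labels for weighted planar graphs need $\Omega(\sqrt n)$ bits. Abboud and Dahlgaard [AD16] proved conditional lower bounds for dynamic oracles. Both use a weighted grid in which a shortest path turns once and so reads one entry of a matrix. We use this gadget too. A single such grid gives no bound for static oracles, since the matrix itself can be stored.

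### 1.4 Notation and Preliminaries

Logarithms are in base 2, and $[a]=\{0,\dots,a-1\}$. We use three standard facts.

- **(F1)** For $0<k\le S$, a set of size $S$ has at most $(eS/k)^k$ subsets of size at most $k$.
- **(F2)** A uniformly random perfect matching of $K_{B,B}$ contains $j$ given edges with probability at most $(B-j)!/B!\le(e/B)^j$.
- **(F3)** In an affine subspace of $\mathbb R^X$ of dimension $r$, there are $r$ coordinates whose values determine the point.

### 1.5 Overview of Techniques

Think of a query as a straight line that starts at height $u$ and has slope $\theta$. The graph is a sequence of $D$ strips. Strip $i$ has length $B^{2i}$ and ends in terminals that are $B^i$ apart. The cost of crossing a strip is quadratic in the displacement, so shortest paths stay close to straight lines.

The path turns once in each strip and picks up a random number stored at that point. The turning point in strip $i$ reveals $u$ with precision $B^{i-1}$ and $\theta$ with precision $B^{-i}$. So each strip forgets one digit of $u$ and learns one digit of $\theta$, just as a level of a butterfly does. The product of the two precisions is the same in every strip, and therefore all strips have about the same size. A similar exchange of position for slope underlies fast Radon transforms [Bra98]. The butterfly is not a subgraph here. It only describes which turning points different queries share.

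Expansion fails for single queries, because all the queries with $u$ in a short interval reveal little. We therefore consider random batches of queries that cover the butterfly. A subspace of small dimension is very unlikely to contain the shortest paths of a quarter of a batch. If $t$ is small, there are too few sets of cells to make up for this, so some small set of cells answers many linearly independent queries. These answers hold more bits than the cells do.

## 2 The Hard Graphs

### 2.1 The Construction

Let $B\ge2^{36}$ be a power of four, let $D\ge1$, and let $N$ be a positive multiple of $B^{2D}$. For $0\le i\le D$ put
$$h_i=B^i,\qquad \ell_i=B^{2i},\qquad x_i=\ell_1+\dots+\ell_i .$$
Thus $x_0=0$ and $x_i\le\frac54\ell_i$. Let $V_i$ be the set of multiples of $h_i$ in $[0,N+3x_i]$.

**Vertices.** There is a *terminal* $(i,y)$ for each $y\in V_i$. For $1\le i\le D$, strip $i$ has a *crossing* $(i,a,b)$ for each $a\in V_{i-1}$ and $b\in V_i$ with $0\le b-a\le3\ell_i$. Let $X$ be the set of all crossings.

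**Edges.** Strip $i$ consists of two families of paths.

- The *in-wire* of $a\in V_{i-1}$ starts at terminal $(i-1,a)$ and visits the crossings $(i,a,b)$ in increasing order of $b$.
- The *out-wire* of $b\in V_i$ visits the crossings $(i,a,b)$ in decreasing order of $a$ and ends at terminal $(i,b)$.

The graph is undirected, but we call these directions *forward*.

Let $H_0=0$ and $H_i=H_{i-1}+3\ell_i+2$. Give terminal $(i,y)$ the *height* $H_i$, and crossing $(i,a,b)$ the height $H_{i-1}+1+b-a$. Every forward step raises the height by at least 1.

**Weights.** Put
$$Z=B^{4D},\qquad K=ZDB^2,\qquad M=10D^2B^{6D+2}.$$
The data is a vector $z\in[Z]^X$. The *cost* of a crossing is
$$c_i(a,b)=K\,\frac{(b-a)^2}{\ell_i}+z(i,a,b).$$
This is an integer, because $h_{i-1}$ divides $b-a$. It is at most $M/D$.

The first edge of an in-wire has *charge* equal to the cost of its crossing. A later edge, entering $(i,a,b)$, has charge
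$$\gamma_i(a,b)=c_i(a,b)-c_i(a,b-h_i).$$
This is positive, as it is at least $Kh_i^2/\ell_i-Z=K-Z$. Edges of out-wires have charge 0.

The *weight* of an edge is its charge plus $M$ times the difference in height between its ends. Call the resulting graph $G_z$. Only its weights depend on $z$.

**Lemma 2.1.** *The graph $G_z$ is planar, has maximum degree four, and has at most $25DNB$ vertices. The terminals $(0,y)$ and $(D,y)$ lie on the outer face. All weights are positive integers at most $M(H_D+1)\le B^{11D}$.*

*Proof.* Draw strip $i$ in the band $-\frac12\le b-a\le3\ell_i+\frac12$ of the $(a,b)$-plane, placing each crossing at the point $(a,b)$. Put terminal $(i-1,a)$ at $(a,a-\frac12)$ and terminal $(i,b)$ at $(b-3\ell_i-\frac12,b)$. In-wires are vertical, out-wires are horizontal, and wires meet only at crossings. The terminals appear in increasing order on the two sides of the band, so consecutive bands can be glued along their common terminals. The first and last terminals then lie on the two free sides.

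We have $|V_i|\le6N/h_i$, and an in-wire of strip $i$ has at most $3B^i+1\le4B^i$ crossings. So each strip has at most $24NB$ crossings, and there are at most $12N$ terminals in all. Finally $H_D+1\le4B^{2D}$, which gives $M(H_D+1)\le40D^2B^{8D+2}\le B^{11D}$. ∎

### 2.2 Computing Distances

A *route* from $u\in V_0$ to $v\in V_D$ is a sequence $u=y_0,y_1,\dots,y_D=v$ such that every $(i,y_{i-1},y_i)$ is a crossing. Let $\chi_y\in\{0,1\}^X$ be the indicator vector of these $D$ crossings. The cost of the route is
$$\sum_{i=1}^D c_i(y_{i-1},y_i)=K\,E(y)+\langle\chi_y,z\rangle,\qquad\text{where}\quad E(y)=\sum_{i=1}^D\frac{(y_i-y_{i-1})^2}{\ell_i}. \tag{1}$$

**Lemma 2.2.** *If there is a route from $u$ to $v$, then the distance between $(0,u)$ and $(D,v)$ is $MH_D$ plus the minimum cost of such a route. In particular it is at most $B^{11D}$.*

*Proof.* Given a route, follow in each strip the in-wire of $y_{i-1}$ and then the out-wire of $y_i$. The charges telescope, so this path has weight $MH_D$ plus the cost of the route. The cost is at most $M$. A path with a backward step has weight at least $M(H_D+2)$, so shortest paths use only forward steps.

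It remains to show that a forward path from $(i-1,a)$ to $(i,b)$ has charge at least $c_i(a,b)$, and that $(i,a,b)$ is a crossing. Such a path begins with the first edge of the in-wire of $a$. It then raises its last coordinate to $b$ in steps of $h_i$. The step that reaches a value $b'$ lies on the in-wire of some $a'\le a$. Since $0\le b'-a\le b'-a'\le3\ell_i$, the corresponding step on the in-wire of $a$ also exists. If $a'<a$, then
$$\gamma_i(a',b')-\gamma_i(a,b')\ \ge\ \frac{2Kh_i(a-a')}{\ell_i}-2Z\ \ge\ \frac{2K}{B}-2Z\ >\ 0.$$
So the total charge is at least that of the in-wire of $a$ up to $(i,a,b)$, which is $c_i(a,b)$. ∎

We now define the hard queries. A *query* is a pair $q=(u,s)\in[N]\times[B^D]$. Its *slope* is $\theta=1+s/B^D$, and its *line* is the sequence $L_i=u+\theta x_i$. It asks for the distance between $(0,u)$ and $(D,v)$, where $v=h_D\lfloor L_D/h_D\rfloor$.

A route from $u$ to $v$ is *straight* for $q$ if $|y_i-L_i|\le h_i$ for all $i$. A query has at most $3^D$ straight routes.

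**Lemma 2.3 (Shortest routes are straight).** *For every $z$ and every query there is a route from $u$ to $v$, and every route of minimum cost is straight.*

*Proof.* First minimize $E(y)$ over all sequences with $y_0=u$, $y_D=v$ and $y_i\in h_i\mathbb Z$, whether or not they are routes. Let $y$ be any minimizer, and put $\zeta_i=|y_i-L_i|/h_i$. Then $\zeta_0=0$ and $\zeta_D\le1$.

Let $0<i<D$. As a function of $y_i$ alone, $E$ is a quadratic with its minimum at $(1-\lambda)y_{i-1}+\lambda y_{i+1}$, where $\lambda=\ell_i/(\ell_i+\ell_{i+1})\le B^{-2}$. So $y_i$ is within $h_i/2$ of this point. Also $L_i=(1-\lambda)L_{i-1}+\lambda L_{i+1}$. Subtracting gives
$$\zeta_i\le\frac12+\frac{\zeta_{i-1}}B+\frac{\zeta_{i+1}}B .$$
If $\zeta=\max_i\zeta_i$ exceeded 1, it would be attained at such an $i$. Then $\zeta\le\frac12+2\zeta/B$, which is impossible. Hence $\zeta_i\le1$ for all $i$.

It follows that $y_i-y_{i-1}$ is within $2h_i$ of $\theta\ell_i$, and so lies in $[0,3\ell_i]$. Thus every minimizer of $E$ is a straight route.

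In (1), the term $KE(y)$ is a multiple of $ZD$, while $0\le\langle\chi_y,z\rangle<ZD$. So a route of minimum cost minimizes $E$ among routes. It is therefore one of the minimizers above. ∎

## 3 The Lower Bound

### 3.1 Preliminaries

For a query $(u,s)$ write $u^{(i)}=\lfloor u/B^i\rfloor$ and $s^{(i)}=\lfloor s/B^{D-i}\rfloor$.

The *butterfly* has levels $0,\dots,D$. Level $i$ has the $N$ nodes $[N/B^i]\times[B^i]$, and the query visits node $(u^{(i)},s^{(i)})$ there. Its *arc* from level $i-1$ to level $i$ is specified by the pair $(u^{(i-1)},s^{(i)})$. The arcs with given values of $u^{(i)}$ and $s^{(i-1)}$ form a copy of $K_{B,B}$, which we call a *switch*. Queries correspond one to one with paths from level 0 to level $D$.

Choose a uniformly random perfect matching in every switch, independently. The chosen arcs form $N$ disjoint paths, one for each $u\in[N]$. We call these $N$ queries a *random batch*. For each $u$, the value of $s$ is uniform in $[B^D]$.

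The next lemma is the only link between the butterfly and the planar graph.

**Lemma 3.1.** *For each crossing $(i,a,b)$ there is a set of at most 25 arcs with the following property. If a query has a straight route through this crossing, then its arc into level $i$ belongs to the set.*

*Proof.* Straightness gives $|a-L_{i-1}|\le h_{i-1}$ and $|b-L_i|\le h_i$. Put $\hat\theta=(b-a)/\ell_i$. Then $|\theta-\hat\theta|\le2B^{-i}$, so $s^{(i)}=\lfloor(\theta-1)B^i\rfloor$ has at most five possible values. Moreover $u=L_{i-1}-\theta x_{i-1}$, so
$$|u-(a-\hat\theta x_{i-1})|\le h_{i-1}+2B^{-i}x_{i-1}\le2h_{i-1}.$$
Hence $u^{(i-1)}$ also has at most five possible values. ∎

### 3.2 Expansion

Put
$$m=N/4,\qquad k=mD/10,\qquad\rho=mD\sqrt B .$$

**Lemma 3.2 (Batches expand).** *Fix a straight route for every query $q$, and let $\chi_q$ be its indicator vector. Let $W\subseteq\mathbb R^X$ be a linear subspace of dimension at most $\rho$. The probability that a random batch contains $m$ queries with $\chi_q\in W$ is at most $B^{-mD/4}$.*

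*Proof.* Suppose the batch contains $m$ such queries, and let $g$ be the sum of their vectors. Then $g\in W$, and $g$ is a nonnegative integer vector whose entries add up to $mD$. By (F3), the number of such vectors in $W$ is at most
$$\binom{\rho+mD}{mD}\le(2e\sqrt B)^{mD}.$$

The vector $g$ is a multiset of $mD$ crossings. The $m$ queries use $mD$ distinct arcs. By Lemma 3.1, once $g$ is given there are at most $25^{mD}$ possibilities for this set of arcs.

By (F2) and the independence of the switches, a given set of $mD$ arcs lies in the batch with probability at most $(e/B)^{mD}$. A union bound gives probability at most $(50e^2/\sqrt B)^{mD}$. The lemma follows since $50e^2\le B^{1/4}$. ∎

### 3.3 Cell Sampling

Fix a deterministic oracle with $S$ cells and $t$ probes. Call a data vector $z$ *good* if the oracle answers at least half of the queries correctly on $G_z$. A set of cells *resolves* a query if the oracle answers it correctly and probes only cells of that set.

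**Lemma 3.3.** *Suppose that $t\le D/10$ and $k\le S\le B^2k/e$. Let $z$ be good, and fix a route of minimum cost for every query. Then some set of at most $k$ cells resolves $\rho$ queries whose vectors $\chi_q$ are linearly independent.*

*Proof.* The routes are straight by Lemma 2.3. For a set $P$ of at most $k$ cells, let $W_P$ be the span of the vectors of the queries that $P$ resolves. Assume that every $W_P$ has dimension less than $\rho$.

In expectation, at most $N/2$ queries of a random batch are answered incorrectly. By Markov's inequality, with probability at least $1/3$ the batch contains $m$ correctly answered queries. These probe at most $mt\le k$ cells in total, so their vectors all lie in a single $W_P$.

By (F1) there are at most $B^{2k}=B^{mD/5}$ sets $P$, and the subspaces $W_P$ do not depend on the batch. Lemma 3.2 now gives
$$\tfrac13\le B^{mD/5}\cdot B^{-mD/4},$$
which is false. ∎

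### 3.4 Proof of the Main Result

*Proof of Theorem 1.2.* Note that $R\ge1$. Let $B$ be the least power of four with $B\ge2^{36}R^2$, and let
$$D=\left\lfloor\frac{\log\Delta}{11\log B}\right\rfloor .$$
Since $\log B=O(\log(2R))$, it suffices to prove $t\ge(D+1)/20$. This is clear if $D=0$. So assume, for a contradiction, that $D\ge1$ and $t\le D/10$.

Let $N$ be the largest multiple of $B^{2D}$ with $25DNB\le n$. It is positive because $B^{11D}\le\Delta\le n$, and it satisfies $n<50DNB$. By Lemmas 2.1–2.3, the graphs $G_z$ and their queries meet all the restrictions in the theorem. Also $k\le n\le S$ and
$$eS/k\le eRn/k\le2000eRB\le B^2,$$
so Lemma 3.3 applies.

Choose $z$ and the query uniformly at random, and fix the random bits of the oracle so that it errs with probability at most $1/3$. By Markov's inequality, at least a third of all $z$ are good.

With each good $z$ we associate a *record*. It consists of the set of cells from Lemma 3.3, the contents of those cells, and the $\rho$ queries with their routes.

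There are at most $B^{2k}2^{kw}$ choices for the cells and their contents. There are at most $N(3B)^D$ pairs consisting of a query and a straight route. Since $\rho\ge N$, (F1) shows that a set of $\rho$ such pairs can be chosen in at most $(e(3B)^D)^\rho\le B^{2D\rho}$ ways.

From a record we can run the oracle on each of its queries and obtain the correct distance. By Lemma 2.2 and (1), subtracting $MH_D+KE(y)$ from this distance gives $\langle\chi_y,z\rangle$. So a record imposes $\rho$ independent linear equations on $z$. By (F3), it is associated with at most a $Z^{-\rho}=B^{-4D\rho}$ fraction of all data vectors. Therefore
$$\tfrac13\le B^{2k}\,2^{kw}\,B^{-2D\rho}. \tag{2}$$

We have $D\log B\ge(\log\Delta)/22$, and $\rho=10k\sqrt B\ge22kR$. Thus
$$D\rho\log B\ge kR\log\Delta\ge kw .$$
The right side of (2) is then at most $B^{2k-D\rho}<1/3$, a contradiction. ∎

## 4 Applications

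Table 1 lists consequences for $w=\Theta(\log n)$. The first three rows are Theorem 1.2 with $\Delta=n$. The same bounds hold for directed planar graphs, since an undirected edge can be replaced by two arcs.

| Oracle | Space in words | Query time |
|---|---|---|
| exact | $O(n)$ | $\Omega(\log n)$ |
| exact | $n\log^{O(1)}n$ | $\Omega(\log n/\log\log n)$ |
| exact | $n^{1+1/\kappa}$, for $1\le\kappa\le\log n$ | $\Omega(\kappa)$ |
| $(1+\epsilon)$-approximate, $\epsilon\ge1/n$ | $n\log^{O(1)}n$ | $\Omega(\log(1/\epsilon)/\log\log n)$ |

*Table 1: Lower bounds for planar distance oracles.*

*Proof of Theorem 1.3.* Take $\Delta=\lfloor1/(2\epsilon)\rfloor$, so that $2\le\Delta\le n$. If the true distance is an integer $d\le\Delta$, then a correct approximate answer lies in $[d,d+\frac12]$, and rounding it down gives $d$. So Theorem 1.2 applies, and $R\le Sw/n$. ∎

## 5 A Matching Upper Bound

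The lower bound in Theorem 1.4 follows from Theorem 1.2. The upper bound is a multiway version of the recursion of Das, Kipouridis, Probst Gutenberg and Wulff-Nilsen [DKPW22]. It rests on Klein's observation [Kle05] that a shortest path tree changes little as its root moves around a face. We include the short proof.

**Lemma 5.1.** *For every integer $\beta\ge2$, MSSP can be solved with $O(n\beta\lceil\log_\beta n\rceil)$ words and $O(\lceil\log_\beta n\rceil)$ query time.*

*Proof.* We may assume that the graph is simple and connected. Make shortest paths unique by an infinitesimal perturbation. List the vertices of the face as $v_1,\dots,v_f$, in order of first appearance along its boundary. Let $p_i(v)$ be the first edge on the shortest path from $v$ to $v_i$, with $p_i(v_i)=\bot$.

For a fixed vertex $v$ and edge $\eta$, the indices $i$ with $p_i(v)=\eta$ form a cyclic interval. Otherwise, deleting $\eta$ from the shortest path tree of $v$ would leave two disjoint paths joining interleaved pairs of vertices on one face, which planarity forbids. So $p_i(v)$ changes at most $\deg(v)+1$ times as $i$ increases. Over all $v$ there are $O(n)$ changes.

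Split $\{1,\dots,f\}$ recursively into $\beta$ intervals, down to singletons. Call $v$ *active* for an interval $I$ if $v=v_i$ for some $i\in I$, or if $p_i(v)$ is not the same for all $i\in I$. A vertex that is active for a subinterval of $I$ is active for $I$. The intervals at any one depth have $O(n)$ active vertices in total, counted with multiplicity.

From any vertex $v$, follow the common edges $p_i$, $i\in I$, until reaching a vertex $r_I(v)$ that is active for $I$. Let $o_I(v)$ be the length of this walk. Then
$$\mathrm{dist}(v,v_i)=o_I(v)+\mathrm{dist}(r_I(v),v_i)\qquad\text{for all }i\in I. \tag{3}$$

For the top interval $I$, store $o_I(v)$ and a pointer to $r_I(v)$ for every vertex $v$. For each child $J$ of any interval $I$, store $o_J(v)$ and a pointer to $r_J(v)$ only for the vertices $v$ that are active for $I$. This takes $O(n\beta)$ words per depth.

A query $(v,v_i)$ applies (3) to the intervals containing $i$, from the top down, in constant time each. It ends at $v_i$, the only vertex that is active for $\{i\}$. ∎

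Choose $\beta=\Theta(S/(n\log n))$ so that the structure fits in $S$ words. For $S\ge n\log^{1+\delta}n$ we have $\log\beta=\Omega(\log(S/n))$, which completes the proof of Theorem 1.4.
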